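\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools}
\usepackage{enumitem}
\usepackage{a4wide}
\usepackage{hyperref}
\setlist[enumerate,1]{label=(\roman*)}
\swapnumbers

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\hh}{\widehat{h}_{f}}
\newcommand{\caC}{\mathcal{C}}
\newcommand{\caE}{\mathcal{E}}
\newcommand{\caI}{\mathcal{I}}
\newcommand{\caM}{\mathcal{M}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\caP}{\mathcal{P}}
\newcommand{\caR}{\mathcal{R}}
\newcommand{\caT}{\mathcal{T}}
\newcommand{\caU}{\mathcal{U}}
\newcommand{\caV}{\mathcal{V}}
\newcommand{\caW}{\mathcal{W}}
\newcommand{\caY}{\mathcal{Y}}
\newcommand{\sF}{\mathscr{F}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
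\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ess}{ess}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pr}{pr}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[proposition]{Notation}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title{On the essential minimum for endomorphisms of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a lower bound of Amoroso--David type for the canonical heights of almost all endomorphisms of projective space. Fix
$k,d\ge 2$ and $\varepsilon>0$. There is a constant $c>0$ such that, for all $f$ in a set of density one of endomorphisms of
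$\P^{k}_{\Q}$ of degree $d$, every hypersurface of degree $\delta$ contains only finitely many algebraic points of canonical
height at most $c\,h(f)\,\delta^{-1-\varepsilon}$. The dependence on the height $h(f)$ of the map is optimal, and the exponent of
$\delta$ is optimal up to $\varepsilon$. The main tool is an entropy estimate for the orbit of a curve at a prime dividing the
resultant of $f$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $V$ be a subvariety of a projective variety over $\Qb$ that carries a canonical height. The \emph{essential minimum} of $V$ is
the infimum of the real numbers $t$ for which the points of height at most $t$ are Zariski dense in $V$. Bogomolov's problem asks
when this number is positive. Its quantitative form asks how large it is in terms of the \emph{obstruction degree} $\omega(V)$,
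the least degree of a hypersurface containing $V$.

For algebraic groups the quantitative problem has a long history. F.~Amoroso and S.~David proved in~\cite{AD} that a proper
subvariety $V$ of $\mathbb{G}_{m}^{k}$ lying in no translate of a proper subtorus satisfies
\begin{equation}
\label{eq:AD}
\ess(V)\ge c(k,\varepsilon)\,\omega(V)^{-1-\varepsilon}
\end{equation}
for every $\varepsilon>0$. In fact they lose only a power of $\log\omega(V)$; see also~\cite{AV}. For abelian varieties, S.~David
and P.~Philippon~\cite{DP} conjectured a bound of the same shape that is moreover linear in the height of the ambient variety.
A.~Galateau~\cite{Ga} obtained the analogue of~\eqref{eq:AD} on a fixed abelian variety, under a hypothesis on its ordinary primes.

Let now $f$ be an endomorphism of $\P^{k}$ of degree $d\ge 2$, with canonical height $\hh$ as defined in~\cite{CS}. The dynamical
Bogomolov conjecture of S.\,W.~Zhang~\cite{Z2}, which has to be amended in the presence of extra symmetries~\cite{GTZ}, predicts
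that the subvarieties with vanishing essential minimum are preperiodic. It is known for split maps of $(\P^{1})^{k}$ by~\cite{GNY},
and uniform versions for these maps are obtained in~\cite{MS},~\cite{DM}, and~\cite{JY}. For maps that are not built from
one-dimensional ones, R.~Dujardin, C.~Favre, and M.~Ruggiero~\cite{DFR} treat regular polynomial maps of the plane under a
condition at infinity. The weaker statement about preperiodic points is known for lifts of Frobenius by J.~Xie~\cite{Xi}, and for
maps with algebraically independent coefficients by N.~Fakhruddin~\cite{Fa}. For uniformity questions in families we refer
to~\cite{GT}. On the quantitative side, N.\,M.~Mavraki and J.\,W.~Yap~\cite{MY} prove a quantitative form of Zhang's fundamental
inequality for all polarized endomorphisms.

As far as we know, none of these works gives an analogue of~\eqref{eq:AD} for endomorphisms of $\P^{k}$ without a group or product
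structure, even with a worse exponent. The proofs in~\cite{AD} and~\cite{Ga} translate $V$ by torsion points, an operation which is
not available for a general map. The purpose of this paper is to prove such an analogue, together with the linear dependence on
the height suggested by~\cite{DP}, for almost all endomorphisms over $\Q$.

\subsection{Main results}
Fix $k,d\ge 2$, and order the endomorphisms of $\P^{k}_{\Q}$ of degree $d$ by the logarithmic height $h(f)$ of their coefficients.
Our main result is Theorem~\ref{thm:main}. For every $\varepsilon>0$, it provides a constant $c=c(k,d,\varepsilon)>0$ and a set of
endomorphisms $f$ of density one such that, for every hypersurface $Y\subset\P^{k}_{\Qb}$ of degree $\delta$, the set
\begin{equation}
\label{eq:intro}
\big\{x\in Y(\Qb)\,\big\vert\,\hh(x)\le c\,h(f)\,\delta^{-1-\varepsilon}\big\}
\end{equation}
is finite. Thus every subvariety $V$ with $0<\dim(V)<k$ satisfies
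\begin{displaymath}
\ess_{f}(V)\ge c\,h(f)\,\omega(V)^{-1-\varepsilon}.
\end{displaymath}
There is no exceptional subvariety. The preimages of a hyperplane show that neither the factor $h(f)$ nor the exponent $-1$ can be
improved.

The proof takes place at the primes dividing the resultant of $f$. At most of them, the reduction of $f$ is a rational map with a
single point of indeterminacy $I$. Suppose that a curve $C\subseteq Y$ has essential minimum at most about $h(f)/d^{n}$. We
estimate in two ways how often the first $n$ iterates of its small points reduce to $I$. The product formula and an auxiliary
polynomial show that this happens, on average, at least about $n/d^{k}$ times. Our second result, Theorem~\ref{thm:local}, is
purely local and bounds the same average from above by about
\begin{displaymath}
\frac{\log_{d}\delta+(k-1)n}{k\,d^{k}}.
\end{displaymath}
The reason is that each return to $I$ produces entropy close to $k\,d^{k}\log d$, while the hypersurface $Y$ supports at most
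$\delta\,d^{(k-1)n}$ itineraries. Comparing the two estimates shows that $d^{n}$ is at most about $\delta$.

Several ingredients have antecedents. P.~Le Boudec and N.\,M.~Mavraki~\cite{LM} proved lower bounds for the canonical heights of
rational points for almost all polynomials in one variable. The dimension counts in Propositions~\ref{prop:balanced}
and~\ref{prop:aux} are finite versions of the variational method of~\cite{SUZ} and~\cite{Yu}. Adding up entropies along the
branches of a tree is a familiar device in fractal geometry, see~\cite{HS}. Our zero estimate is deduced from a theorem
of~\cite{Fa} by a density argument in the spirit of~\cite{BGT}.

\subsection{Outline}
Section~\ref{sec:pre} contains the facts on heights that we need, the geometric sieve, and the zero estimate.

Section~\ref{sec:deg} is geometric. It studies rational maps with one reduced point of indeterminacy, and the multiplicities of a
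curve along the backward orbit of that point.

In Section~\ref{sec:local}, we attach to a $p$-adic curve a random walk on the components of a model, and we use it to prove the
local estimate.

In Section~\ref{sec:global}, we construct the auxiliary polynomial and prove the main theorem.

\section{Arithmetic prerequisites}
\label{sec:pre}

In this section we fix our notation and collect the general tools. The integers $k,d\ge 2$ are fixed throughout, and
$c_{1},c_{2},\ldots$ denote positive constants that depend only on them. Curves and subvarieties are irreducible. A
\emph{hypersurface of degree $\delta$} is the zero set of a non-zero form of degree $\delta$, and it may be reducible.

\subsection{Heights and their local terms}

\begin{notation}
Let $\caM$ be the affine space over $\Z$ of tuples $F=(F_{0},\ldots,F_{k})$ of forms of degree $d$ in $x_{0},\ldots,x_{k}$. The
resultant $\Res$ is a homogeneous polynomial of degree $(k+1)d^{k}$ on $\caM$. Its zero set $\caR\subset\caM$ is the image of
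\begin{displaymath}
\widetilde{\caR}\coloneqq\{(F,x)\in\caM\times\P^{k}_{\Z}\,\vert\,F(x)=0\}.
\end{displaymath}
Since $\widetilde{\caR}$ is a vector bundle over $\P^{k}_{\Z}$, the set $\caR$ is irreducible and dominates $\Spec(\Z)$. We give it
the reduced structure.

Let $\End_{d}$ be the set of endomorphisms of $\P^{k}_{\Q}$ of degree $d$. For $f\in\End_{d}$, we fix one of the two lifts
$F\in\caM(\Z)$ with coprime coefficients. We write $\vert F\vert$ for the largest absolute value of a coefficient and put
$h(f)\coloneqq\log\vert F\vert$. A subset of $\End_{d}$ has \emph{density one}, if its proportion among the maps with $h(f)\le t$
tends to $1$ as $t\to\infty$.
\end{notation}

Let $h$ be the absolute logarithmic Weil height on $\P^{k}(\Qb)$, defined with the maximum norms $\Vert\cdot\Vert_{v}$. The
canonical height is $\hh=\lim_{n}d^{-n}h\circ f^{n}$. It is non-negative and satisfies $\hh\circ f=d\,\hh$.

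\begin{definition}
For a prime $p$ and for the archimedean place, we define functions on $\P^{k}(\Qb_{v})$ by
\begin{displaymath}
\lambda_{p}(x)\coloneqq-\log\frac{\Vert F(x)\Vert_{p}}{\Vert x\Vert_{p}^{d}}\qquad\text{and}\qquad
\lambda_{\infty}(x)\coloneqq-\log\frac{\Vert F(x)\Vert_{\infty}}{\vert F\vert\,\Vert x\Vert_{\infty}^{d}}.
\end{displaymath}
If $x$ is defined over a number field, $\Lambda_{v}(x)$ denotes the mean of $\lambda_{v}(\sigma x)$ over the embeddings $\sigma$ of
that field into $\Qb_{v}$. We put $r_{p}\coloneqq-\log\vert\Res(F)\vert_{p}$ and $r_{\infty}\coloneqq\max(0,\sup\lambda_{\infty})$.
For a set of primes $\caP$, we put
\begin{displaymath}
\rho(\caP)\coloneqq r_{\infty}+\sum_{p\notin\caP}r_{p}.
\end{displaymath}
\end{definition}

\begin{lemma}
\label{lem:heights}
For $f\in\End_{d}$, the following statements hold:
\begin{enumerate}
\item
\label{it:h1}
We have $0\le\lambda_{p}\le r_{p}$, and $\lambda_{p}(x)=0$ unless $x$ reduces to a common zero of $F_{0},\ldots,F_{k}$ modulo $p$.
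\item
\label{it:h2}
We have $\sum_{p}r_{p}\le(k+1)d^{k}h(f)+c_{1}$.
\item
\label{it:h3}
If $h(f)\ge\max(1,r_{\infty})$, then $\vert\hh-h\vert\le c_{2}h(f)$.
\item
\label{it:h4}
For every set of primes $\caP$ and every $x\in\P^{k}(\Qb)$, we have
\begin{displaymath}
\sum_{p\in\caP}\Lambda_{p}(x)\ge d\,h(x)-h(f(x))+h(f)-\rho(\caP).
\end{displaymath}
\end{enumerate}
\end{lemma}
\begin{proof}
For large $N$, the polynomials $\Res(F)x_{i}^{N}$ lie in the ideal of $\Z[x_{0},\ldots,x_{k}]$ generated by $F_{0},\ldots,F_{k}$.
This gives $\lambda_{p}\le r_{p}$, and the rest of~\ref{it:h1} is clear. Part~\ref{it:h2} holds because
$\sum_{p}r_{p}=\log\vert\Res(F)\vert$. By the definition of the Weil height,
\begin{displaymath}
h(f(x))=d\,h(x)+h(f)-\sum_{v}\Lambda_{v}(x),
\end{displaymath}
which gives~\ref{it:h4}. Since $\lambda_{\infty}\ge-\log\binom{k+d}{k}$, the same identity shows, under the hypothesis
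of~\ref{it:h3}, that $\vert h\circ f-d\,h\vert\le c_{2}h(f)$. Summing the geometric series proves~\ref{it:h3}.
\end{proof}

\subsection{The geometric sieve}

For an open subset $\caV\subseteq\caR$, let $\caP_{\caV}(f)$ be the set of primes $p$ such that the reduction of $F$ modulo $p$ lies
in $\caV$. It is finite, since its elements divide $\Res(F)$.

\begin{lemma}
\label{lem:sieve}
Let $\caV\subseteq\caR$ be open and non-empty, and let $\eta>0$. The set of $f\in\End_{d}$ with $\rho(\caP_{\caV}(f))\le\eta\,h(f)$
has density one.
\end{lemma}
\begin{proof}
It suffices to show that $\rho(\caP_{\caV}(f))$ is bounded outside a set of arbitrarily small upper density. Primitive vectors have
positive density, so we may count all $F\in\caM(\Z)$ in expanding cubes.

The generic fiber of $\caR\setminus\caV$ has codimension at least two in $\caM_{\Q}$. By Ekedahl's sieve (see~\cite{Ek}
or~\cite[\S~3.2]{Bh}), the upper density of the $F$ that reduce into $\caR\setminus\caV$ modulo some prime $p>P$ tends to zero as
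$P\to\infty$. For the remaining $F$ we have $\rho\le r_{\infty}+\sum_{p\le P}r_{p}$.

For fixed $p$, the set $\{\Res=0\}$ has measure zero in $\caM(\Z_{p})$, so $r_{p}$ is bounded outside a set of arbitrarily small
density. The same is true for $r_{\infty}$, which is a continuous, scale invariant function on the complement of the null set
$\{\Res=0\}$ in $\caM(\R)$.
\end{proof}

\subsection{Hyperplane sections}

For an element $\zeta$ of a field, let $\Pi_{\zeta}$ be the hyperplane $\sum_{i=0}^{k}\zeta^{i}x_{i}=0$. A given point lies on
$\Pi_{\zeta}$ for at most $k$ values of $\zeta$. Means over an effective zero-cycle are always taken with multiplicities.

\begin{lemma}
\label{lem:section}
Let $W\subseteq\P^{k}_{\Qb}$ be a subvariety of positive dimension in which the points with $h\le B$ are Zariski dense, where
$B\ge 1$. Then there is a curve $W_{1}\subseteq W$ such that, for every root of unity $\zeta$ with $W_{1}\not\subseteq\Pi_{\zeta}$,
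the mean of $h$ over $W_{1}\cdot\Pi_{\zeta}$ is at most $c_{3}B$.
\end{lemma}
\begin{proof}
Let $\mathsf{h}(Z)$ be the absolute height of an effective cycle $Z$, that is, the top arithmetic self-intersection number on $Z$ of
$\caO(1)$ with the Fubini--Study metric. On points, $h\le\mathsf{h}\le h+\frac{1}{2}\log(k+1)$. Zhang's
inequality~\cite[Theorem~5.2]{Z1} gives
\begin{displaymath}
\mathsf{h}(W)\le(\dim(W)+1)\deg(W)\big(B+\tfrac{1}{2}\log(k+1)\big).
\end{displaymath}
The linear form defining $\Pi_{\zeta}$ has integral coefficients and norm at most $\sqrt{k+1}$ at each archimedean place. Hence the
induction formula for heights~\cite[Proposition~3.2.1]{BGS} gives
\begin{displaymath}
\mathsf{h}(Z\cdot\Pi_{\zeta})\le\mathsf{h}(Z)+\tfrac{1}{2}\log(k+1)\deg(Z)
\end{displaymath}
for every subvariety $Z\not\subseteq\Pi_{\zeta}$ of positive dimension. We cut $W$ by such hyperplanes until we reach a curve
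$W_{1}$, keeping each time a component for which $\mathsf{h}/\deg$ is smallest. One more application of the last inequality
proves the claim.
\end{proof}

\subsection{A zero estimate}

We will use the following case of~\cite[Theorem~1.1]{Fa}.

\begin{theorem}[Fakhruddin]
\label{thm:fak}
Let $\mathbf{f}$ be an endomorphism of $\P^{k}_{\C}$ of degree $d$ whose coefficients are algebraically independent over $\Q$. Then
every infinite subset of a forward orbit of $\mathbf{f}$ is Zariski dense.
\end{theorem}

\begin{corollary}
\label{cor:zero}
Let $D\ge 1$ and $0<\eta<1$. There are an integer $M$ and a dense open subset $\caU\subseteq\caM_{\Q}$ with the following property.
If $f\in\End_{d}$ has $F\in\caU(\Q)$, then for every hypersurface $S$ of degree $D$, every curve $C$ over $\Qb$, and every $n$,
\begin{displaymath}
\#\{0\le j<n\,\vert\,f^{j}(C)\subseteq S\}\le\eta n+M.
\end{displaymath}
\end{corollary}
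\begin{proof}
For a finite set $A\subset\N=\{0,1,\ldots\}$, consider the pairs $(F,S)$ with $\Res(F)\ne 0$ and
\begin{displaymath}
\dim\bigcap_{j\in A}f^{-j}(S)\ge 1,
\end{displaymath}
where $S$ varies in the projective space of forms of degree $D$. By the semicontinuity of fiber dimension they form a closed set,
defined over $\Q$. Its image in $\caM_{\Q}\setminus\caR$ is closed as well. Let $Z_{A}$ be its fiber over the map $\mathbf{f}$ of
Theorem~\ref{thm:fak}, and call $A$ \emph{persistent} if $Z_{A}\ne\emptyset$. Subsets of persistent sets are persistent. So are their
translates inside $\N$, because $\mathbf{f}$ is finite and surjective.

We claim that, for some $M$, no subset of $[0,M)$ with more than $\eta M$ elements is persistent. Otherwise, choose such a subset
$A_{M}$ for every $M$, and let the integer $t_{M}\in[0,M]$ minimize the function $u(t)=\#(A_{M}\cap[0,t))-\eta t/2$. Then
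\begin{displaymath}
M-t_{M}\ge u(M)-u(t_{M})\ge\eta M/2\qquad\text{and}\qquad\#\big(A_{M}\cap[t_{M},t_{M}+l)\big)\ge\eta l/2
\end{displaymath}
for $0\le l\le M-t_{M}$. Therefore, a subsequence of the sets $(A_{M}-t_{M})\cap\N$ converges pointwise to an infinite set $A$, all
of whose finite subsets $A'$ are persistent. By noetherianity, the closed sets $Z_{A'}$ have a common point $S$. Again by
noetherianity, $\bigcap_{j\in A}\mathbf{f}^{-j}(S)$ has positive dimension. The preperiodic points of $\mathbf{f}$ are countable, so
this intersection contains a point with infinite orbit. This contradicts Theorem~\ref{thm:fak} and proves the claim.

Let $\caU$ be the complement of $\caR$ and of the finitely many proper closed sets attached to the subsets of $[0,M)$ with more than
$\eta M$ elements. For $F\in\caU(\Q)$, each block of $M$ consecutive integers contains at most $\eta M$ indices $j$ with
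$f^{j}(C)\subseteq S$. The corollary follows.
\end{proof}

\section{Simply degenerate maps}
\label{sec:deg}

In this section we study the maps parametrized by the general points of $\caR$. We work over an algebraically closed field
$\kappa$ of arbitrary characteristic.

\subsection{The backward orbit of the point of indeterminacy}

\begin{definition}
A tuple $F\in\caM(\kappa)$ is \emph{simply degenerate}, if the subscheme of $\P^{k}_{\kappa}$ defined by $F_{0},\ldots,F_{k}$ is a
single reduced point $I$. We write $\varphi\colon\P^{k}\setminus\{I\}\to\P^{k}$ for the map defined by $F$, and we put
\begin{displaymath}
T_{1}\coloneqq\{I\},\qquad T_{\ell+1}\coloneqq\varphi^{-1}(T_{\ell}),\qquad T_{\le L}\coloneqq T_{1}\cup\ldots\cup T_{L}.
\end{displaymath}
The sets $T_{\ell}$ are pairwise disjoint. For $y\in T_{\ell}$, we write $\ell(y)\coloneqq\ell$ and $\mu_{y}\coloneqq d^{-k\ell}$.
\end{definition}

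Let $\beta\colon\widetilde{\P}\to\P^{k}$ be the blow-up of $I$, with exceptional divisor $E$. Then $\varphi$ extends to a morphism
$g\colon\widetilde{\P}\to\P^{k}$ with $g^{\ast}\caO(1)=\beta^{\ast}\caO(d)(-E)$. This line bundle is ample, because $d\ge 2$. Hence
$g$ is finite and flat of degree
\begin{displaymath}
q\coloneqq d^{k}-1.
\end{displaymath}
In particular, $\varphi$ has finite fibers and $\#T_{\ell+1}\le q\,\#T_{\ell}$.

\begin{definition}
A simply degenerate $F$ is \emph{$J$-regular}, if $\#T_{J+1}=q^{J}$.
\end{definition}

If $F$ is $J$-regular, the fiber of $g$ over each point of $T_{\le J}$ consists of $q$ distinct points outside $E$. Thus $g(E)$ does
not meet $T_{\le J}$. Moreover, for $\ell\le J+1$, we have $\#T_{\ell}=q^{\ell-1}$, and $\varphi^{\ell-1}$ is \'etale at the points
of $T_{\ell}$. We record the identities
\begin{equation}
\label{eq:series}
\sum_{\ell\ge 1}q^{\ell-1}d^{-k\ell}=1\qquad\text{and}\qquad\sum_{\ell\ge 1}\ell\,q^{\ell-1}d^{-k\ell}=d^{k}.
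\end{equation}

\begin{definition}
For a curve $\Gamma\subset\P^{k}_{\kappa}$, a point $y\in T_{\ell}$, and an integer $L\ge 1$, we put
\begin{displaymath}
\pi_{y}(\Gamma)\coloneqq\frac{\mult_{y}(\Gamma)}{d^{\ell}\deg(\Gamma)}\qquad\text{and}\qquad
\pi_{>L}(\Gamma)\coloneqq 1-\sum_{y\in T_{\le L}}\pi_{y}(\Gamma).
\end{displaymath}
\end{definition}

The next lemma shows that these numbers measure the degree that $\Gamma$ loses under iteration.

\begin{lemma}
\label{lem:curves}
Let $F$ be $J$-regular, and let $\psi_{0}$ be a non-constant morphism from a smooth projective curve to $\P^{k}$, with image
$\Gamma$. Let $\psi_{j}$ be the non-constant morphism that extends $\varphi^{j}\circ\psi_{0}$. Put $a_{j}=\deg\psi_{j}^{\ast}\caO(1)$,
and let $e_{j}(z)$ be the order at $z$ of the pull-back under $\psi_{j}$ of the ideal of $I$. Then the following statements hold:
\begin{enumerate}
\item
\label{it:c1}
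We have $a_{j+1}=d\,a_{j}-\sum_{z}e_{j}(z)\ge(d-1)a_{j}$.
\item
\label{it:c2}
If $\psi_{i}(z)=\psi_{j}(z)=I$ and $i<j$, then $j-i>J$.
\item
\label{it:c3}
Let $\ell\le J$. Then $\psi_{\ell-1}(z)=I$ if and only if $\psi_{0}(z)\in T_{\ell}$, and for $y\in T_{\ell}$ we have
\begin{displaymath}
\pi_{y}(\Gamma)=\sum_{\psi_{0}(z)=y}\frac{e_{\ell-1}(z)}{d^{\ell}a_{0}}.
\end{displaymath}
\item
\label{it:c4}
For $L\le J$, we have $\pi_{>L}(\Gamma)=a_{L}/(d^{L}a_{0})\ge 2^{-L}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The forms $F_{i}$ generate the ideal of $I$, so the sections $\psi_{j}^{\ast}F_{i}$ have the common divisor $\sum_{z}e_{j}(z)[z]$.
This gives the equality in~\ref{it:c1}. Pulling back a general hyperplane through $I$ shows that $\sum_{z}e_{j}(z)\le a_{j}$.

In~\ref{it:c2}, we may assume that $\psi_{l}(z)\ne I$ for $i<l<j$. Then $\psi_{i+1}(z)$ lies both in $g(E)$ and in $T_{j-i}$, which
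forces $j-i>J$.

If $\psi_{\ell-1}(z)=I$ with $\ell\le J$, then~\ref{it:c2} shows that $\psi_{i}(z)\ne I$ for $i<\ell-1$. Hence
$\psi_{0}(z)\in T_{\ell}$, and the converse is clear. As $\varphi^{\ell-1}$ is \'etale at $y=\psi_{0}(z)$, the number $e_{\ell-1}(z)$
is the order at $z$ of the pull-back under $\psi_{0}$ of the ideal of $y$. These orders add up to $\mult_{y}(\Gamma)$ times the
degree $a_{0}/\deg(\Gamma)$ of $\psi_{0}$ onto its image. This proves~\ref{it:c3}. Part~\ref{it:c4} follows from~\ref{it:c1}
and~\ref{it:c3}.
\end{proof}

\subsection{The generic simply degenerate map}

The points of $\caM$ over which the fiber of the proper morphism $\widetilde{\caR}\to\caM$ has length at most one form an open set,
and over this set the morphism is a closed immersion. Therefore, the simply degenerate tuples form an open subscheme
$\caR^{\circ}\subseteq\caR$ that is smooth over $\Z$, and $I$ is a section of $\P^{k}$ over it. The example in the next proof shows
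that $\caR^{\circ}$ is not empty. Let $K$ be its function field, and let $\mathbf{F}\in\caM(K)$ be its generic point.

\begin{lemma}
\label{lem:galois}
The tuple $\mathbf{F}$ is $J$-regular for every $J$, and $\Gal(\overline{K}/K)$ acts transitively on each of its sets $T_{\ell}$.
\end{lemma}
\begin{proof}
For $\ell\ge 2$, let $\caT_{\ell}\to\caR^{\circ}_{\Q}$ be the scheme of chains $(z_{1},\ldots,z_{\ell-1})$ of points of
$\widetilde{\P}$ with $g(z_{1})=I$ and $g(z_{i+1})=\beta(z_{i})$. It is finite and flat of degree $q^{\ell-1}$. The chains with no
$z_{i}$ on $E$ correspond bijectively to the points of $T_{\ell}$.

We compute one fiber. Over $\C((t))$, consider
\begin{displaymath}
F_{0}=x_{0}^{d-1}x_{1},\qquad F_{1}=x_{k}^{d}-t\,x_{0}^{d-1}x_{1},\qquad F_{i}=x_{0}^{d-1}x_{i}-x_{i-1}^{d}\quad(2\le i\le k).
\end{displaymath}
This tuple is simply degenerate, and $I$ is the origin of the chart $x_{0}=1$. In this chart, a point $x$ with $x_{1}\ne 0$ is mapped
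to $y$ if and only if
\begin{displaymath}
x_{k}^{d}=(t+y_{1})x_{1}\qquad\text{and}\qquad x_{i}=x_{i-1}^{d}+y_{i}x_{1}\quad(2\le i\le k).
\end{displaymath}
Define polynomials in one variable $u$ by $P_{1}=1$ and $P_{i}=u^{d-1}P_{i-1}^{d}+y_{i}$. The equations say that
$x_{i}=x_{1}P_{i}(x_{1})$ and that $x_{1}$ is a root of
\begin{displaymath}
u^{d-1}P_{k}(u)^{d}-(t+y_{1}),
\end{displaymath}
which is monic of degree $q$. Suppose that the $y_{i}$ lie in the maximal ideal of a finite extension of $\C((t))$ in which
$t+y_{1}$ is a uniformizer. Then this is an Eisenstein polynomial. A root $x_{1}$ is a uniformizer of a totally ramified extension of
degree $q>1$. In that extension the $x_{i}$ lie in the maximal ideal, and $t+x_{1}$ is a uniformizer.

Starting from $y=I$, we obtain by induction a chain that avoids $E$ and generates a field of degree $q^{\ell-1}$. So this fiber of
$\caT_{\ell}$ is the spectrum of a field. Over the local ring of the corresponding point of $\caR^{\circ}_{\Q}$, the scheme
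$\caT_{\ell}$ is therefore finite, \'etale, and connected, and none of its chains meets $E$. That local ring is normal, so the generic
fiber is the spectrum of a field too. Both claims follow.
\end{proof}

\begin{corollary}
\label{cor:finite}
For the tuple $\mathbf{F}$, a hypersurface $S\subset\P^{k}_{\overline{K}}$ meets only finitely many of the sets $T_{\ell}$.
\end{corollary}
\begin{proof}
After adding its conjugates, we may assume that $S$ is defined over $K$. If $S$ meets $T_{\ell}$, it contains $T_{\ell}$ by
Lemma~\ref{lem:galois}. Compose $k-1$ general linear forms vanishing at $I$ with the $(\ell-1)$-st iterate of $\mathbf{F}$. Since
$\varphi^{\ell-1}$ is \'etale along $T_{\ell}$, the points of $T_{\ell}$ are isolated common zeros on $S$ of the resulting forms.
B\'ezout's inequality gives $q^{\ell-1}\le\deg(S)\,d^{(k-1)(\ell-1)}$. This bounds $\ell$, because $q>d^{k-1}$.
\end{proof}

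\subsection{Balanced curves}

Fix an integer $L_{0}\ge 1$ and a real number $0<\eta<1$.

\begin{definition}
A curve $\Gamma$ is \emph{balanced}, if $\pi_{y}(\Gamma)\ge(1-\eta)\mu_{y}$ for all $y\in T_{\le L_{0}}$.
\end{definition}

\begin{proposition}
\label{prop:balanced}
There are an integer $J\ge\max(L_{0},1/\eta)$ and a non-empty open subset $\caV\subseteq\caR^{\circ}$ such that every geometric point
$F$ of $\caV$ is $J$-regular and has the following property. For every curve $\Gamma$ that is not balanced, there is an integer
$1\le L\le J$ with
\begin{displaymath}
L\,\pi_{>L}(\Gamma)\ge 1/\eta.
\end{displaymath}
\end{proposition}
\begin{proof}
We first work with $\mathbf{F}$. For $y_{0}\in T_{\le L_{0}}$, put $\mu=\mu_{y_{0}}$ and $b=(1-\eta/2)\mu$, and define weights
\begin{displaymath}
t_{y_{0}}=1+b\tau-\tau\qquad\text{and}\qquad t_{y}=1+b\tau\quad(y\ne y_{0}).
\end{displaymath}
By~\eqref{eq:series}, the sum over the whole backward orbit of $I$ is
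\begin{displaymath}
\sum_{y}t_{y}^{k}\mu_{y}=(1-\mu)(1+b\tau)^{k}+\mu(1+b\tau-\tau)^{k}=1-k(\mu-b)\tau+O(\tau^{2}).
\end{displaymath}
We fix $0<\tau<1$ so small that this is less than $1$ for every $y_{0}\in T_{\le L_{0}}$. We put $\gamma=\tau\eta\,d^{-kL_{0}}/4$ and
choose an integer $L_{1}\ge\max(L_{0},1/(\gamma\eta))$.

Requiring a form of degree $N$ to have multiplicity at least $Nt_{y}d^{-\ell(y)}$ at every $y\in T_{\le L_{1}}$ imposes at most
\begin{displaymath}
\frac{N^{k}}{k!}\sum_{y}t_{y}^{k}\mu_{y}+O(N^{k-1})
\end{displaymath}
linear conditions. Hence, for large $N$, there is a non-zero form $s_{y_{0}}$ of degree $N$ over $\overline{K}$ that satisfies them.
By Corollary~\ref{cor:finite}, there is an $L_{2}\ge L_{1}$ such that none of the finitely many forms $s_{y_{0}}$ vanishes at a point
of $T_{\ell}$ with $\ell>L_{2}$. We choose an integer $J\ge 2^{L_{2}}/\eta$.

We now spread out these data. There is a finitely generated subring $A\subset\overline{K}$ such that $\mathbf{F}\in\caR^{\circ}(A)$,
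the points of $T_{\le J+1}$ extend to disjoint sections over $A$, and the forms $s_{y_{0}}$ have coefficients in $A$. After
localizing $A$, we may assume that these forms do not vanish anywhere on the sections belonging to $T_{\ell}$ for
$L_{2}<\ell\le J$. The image of the dominant morphism $\Spec(A)\to\caR^{\circ}$ contains a non-empty open subset $\caV$.

A geometric point $F$ of $\caV$ lifts to $\Spec(A)$. By counting, its sets $T_{\ell}$ for $\ell\le J+1$ are the specializations of
those of $\mathbf{F}$, so $F$ is $J$-regular. The specialized forms $s_{y_{0}}$ have at least the prescribed multiplicities.

Let $\Gamma$ be a curve that is not balanced for $F$, say $\pi_{y_{0}}(\Gamma)<(1-\eta)\mu$. If $s_{y_{0}}$ vanishes on $\Gamma$,
then $\Gamma$ avoids $T_{\ell}$ for $L_{2}<\ell\le J$. By Lemma~\ref{lem:curves}~\ref{it:c4}, we get
$\pi_{>J}(\Gamma)=\pi_{>L_{2}}(\Gamma)\ge 2^{-L_{2}}$, and we take $L=J$. Otherwise, B\'ezout's theorem for $\Gamma$ and $s_{y_{0}}$
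gives
\begin{displaymath}
1\ge\sum_{y\in T_{\le L_{1}}}t_{y}\pi_{y}(\Gamma)=(1+b\tau)\big(1-\pi_{>L_{1}}(\Gamma)\big)-\tau\pi_{y_{0}}(\Gamma).
\end{displaymath}
Thus $2\pi_{>L_{1}}(\Gamma)\ge\tau(b-\pi_{y_{0}}(\Gamma))\ge\tau\eta\mu/2\ge 2\gamma$, and we take $L=L_{1}$.
\end{proof}

\section{The orbit of a curve at a prime of bad reduction}
\label{sec:local}

In this section we bound the number of returns of a $p$-adic curve to the point of indeterminacy. Fix $0<\eta<1$. By
\eqref{eq:series}, we can choose $L_{0}$ so large that, for every $L_{0}$-regular tuple,
\begin{equation}
\label{eq:L0}
\sum_{y\in T_{\le L_{0}}}\mu_{y}\log\frac{1}{\mu_{y}}+\sum_{y\in T_{\le L_{0}}}\mu_{y}-1\ge(1-\eta)\,k\,d^{k}\log d.
\end{equation}
Let $J$ and $\caV$ be given by Proposition~\ref{prop:balanced}. They depend only on $k$, $d$, and $\eta$.

Throughout the section, we fix $f\in\End_{d}$, a prime $p\in\caP_{\caV}(f)$, an integer $n\ge 1$, a hypersurface $Y$ of degree
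$\delta$ over $\Qb_{p}$, and a curve $C\subseteq Y$ with normalization $\widetilde{C}$. We put $\kappa=\overline{\F}_{p}$. The
symbols $I$, $\varphi$, and $T_{\ell}$ refer to the reduction of $F$.

\subsection{Models and words}

Let $O$ be the ring of integers of the completed maximal unramified extension of a $p$-adic field over which $C$ and $Y$ are defined.
By resolution of singularities for arithmetic surfaces, there is a regular projective model $\caC$ of $\widetilde{C}$ over $O$ on
which the maps $f^{j}$ extend to morphisms
\begin{displaymath}
\phi_{j}\colon\caC\longrightarrow\P^{k}_{O}\qquad(0\le j\le n).
\end{displaymath}
For an irreducible component $X$ of the special fiber, let $m(X)$ be its multiplicity and $\widetilde{X}$ its normalization, and put
$a_{j}(X)=\deg\phi_{j}^{\ast}\caO(1)\vert_{X}$.

Unless $\phi_{j}(X)=\{I\}$, the map $\phi_{j+1}$ agrees generically on $X$ with $\varphi\circ\phi_{j}$. As $\varphi$ has finite
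fibers, $a_{j}(X)>0$ implies $a_{j+1}(X)>0$. Conversely, $a_{j}(X)=0<a_{j+1}(X)$ implies $\phi_{j}(X)=\{I\}$.

\begin{definition}
A component $X$ is \emph{active}, if $a_{n}(X)>0$. Its \emph{birth time} $b(X)$ is then the least $j$ with $a_{j}(X)>0$. Writing
$b=b(X)$, we attach to $X$ the word, the curve, and the weight
\begin{displaymath}
w(X)\coloneqq\big(\phi_{0}(X),\ldots,\phi_{b-1}(X)\big),\qquad\Gamma_{X}\coloneqq\phi_{b}(X),\qquad
\alpha(X)\coloneqq\frac{m(X)\,a_{b}(X)}{d^{b}\deg(C)}.
\end{displaymath}
The letters of $w(X)$ are points of $\P^{k}(\kappa)$, and $w(X)$ is either empty or ends with $I$. Let $\caW$ be the set of these
words.

An \emph{exit} of $X$ is a pair $(z,j)$ with $z\in\widetilde{X}(\kappa)$, $b\le j<n$, and $\phi_{j}(z)=I$. Its word is
$(\phi_{0}(z),\ldots,\phi_{j}(z))$, which begins with $w(X)$. Its multiplicity $e(z,j)$ is the order at $z$ of the pull-back under
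$\phi_{j}$ of the ideal of $I$.
\end{definition}

\begin{lemma}
\label{lem:count}
We have $\#\caW\le\delta\,d^{(k-1)n}$.
\end{lemma}
\begin{proof}
For $0\le j<n$, let $\caY\subset(\P^{k}_{O})^{j+1}$ be the closure of the image of $Y$ under $(\mathrm{id},f,\ldots,f^{j})$. Its
special fiber $\caY_{\kappa}$ has pure dimension $k-1$. Every word in $\caW$ of length $j+1$ is a point of $\caY_{\kappa}$ whose last
coordinate is $I$.

A point $(y_{0},\ldots,y_{j})$ of $\caY_{\kappa}$ satisfies $y_{i}=I$ or $\varphi(y_{i})=y_{i+1}$ for each $i<j$. Hence the last
projection $\pr\colon\caY_{\kappa}\to\P^{k}_{\kappa}$ is finite. By flatness, the degree of $\caY_{\kappa}$ with respect to
$\pr^{\ast}\caO(1)$ is at most $\delta\,d^{(k-1)j}$. Choose $k-1$ hyperplanes that cut out a line through $I$ not contained in
$\pr(\caY_{\kappa})$. Their pull-backs meet in a finite set that contains $\pr^{-1}(I)$, and each point of this set contributes at
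least $1$ to the degree. Therefore,
\begin{displaymath}
\#\caW\le 1+\sum_{j=0}^{n-1}\delta\,d^{(k-1)j}\le\delta\,d^{(k-1)n}.\qedhere
\end{displaymath}
\end{proof}

The degree that is lost at an exit reappears on the components born there.

\begin{lemma}
\label{lem:conservation}
Let $u$ be a word of length $j+1\le n$ that ends with $I$. Then
\begin{displaymath}
\sum_{w(X')=u}m(X')\,a_{j+1}(X')=\sum_{X}\ \sum_{\substack{(z,j)\text{ exit of }X\\ \text{with word }u}}m(X)\,e(z,j).
\end{displaymath}
\end{lemma}
\begin{proof}
The sections $\phi_{j}^{\ast}F_{i}$ are obtained from the coordinates of $\phi_{j+1}$ by multiplying with one section of
$\phi_{j}^{\ast}\caO(d)\otimes\phi_{j+1}^{\ast}\caO(-1)$. Let $\caE$ be the divisor of that section. It is the pull-back of the
subscheme defined by $F_{0},\ldots,F_{k}$, so it is effective and vertical, with support $\phi_{j}^{-1}(I)$.

On each component of $\caE$ the map $\phi_{j}$ is constant, and hence so are $\phi_{0},\ldots,\phi_{j-1}$. Thus
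$(\phi_{0},\ldots,\phi_{j})$ is locally constant on the support of $\caE$. Let $\caE_{u}$ be the part of $\caE$ where it takes the
value $u$. Since $\caE_{u}$ is vertical, we have
\begin{displaymath}
\sum_{X}m(X)\,(\caE_{u}\cdot X)=0.
\end{displaymath}
If $X$ lies in $\caE_{u}$, then $\caE_{u}\cdot X=\caE\cdot X=-a_{j+1}(X)$. This is non-zero exactly when $X$ is active with
$w(X)=u$. If $X$ meets $\caE_{u}$ without lying in it, then $\phi_{j}$ is not constant on $X$. In this case $\caE_{u}\cdot X$ is the
sum of the multiplicities of the exits of $X$ with word $u$, because the reductions of the $F_{i}$ generate the ideal of $I$. The
lemma follows.
\end{proof}

\subsection{A random walk on the components}

We define a random sequence of active components. The first one is chosen among the components with $b(X)=0$, with probability
$\alpha(X)$. These weights add up to $1$, since $\sum_{X}m(X)a_{0}(X)=\deg(C)$.

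Suppose that the walk has reached $X$, and put $b=b(X)$. It then takes the exit $(z,j)$, or stops, with the respective probabilities
\begin{displaymath}
\frac{e(z,j)}{d^{j+1-b}a_{b}(X)}\qquad\text{and}\qquad\frac{a_{n}(X)}{d^{n-b}a_{b}(X)}.
\end{displaymath}
They add up to $1$ by Lemma~\ref{lem:curves}~\ref{it:c1}, applied to the maps $\psi_{i}=\phi_{b+i}\vert_{\widetilde{X}}$. After
taking an exit with word $u$, the walk moves to a component $X'$ with $w(X')=u$, chosen with probability proportional to
$\alpha(X')$. Such components exist by Lemma~\ref{lem:conservation}. Birth times increase strictly, so the walk stops.

\begin{lemma}
\label{lem:walk}
The walk visits an active component $X$ with probability $\alpha(X)$, and it stops there with probability
$m(X)a_{n}(X)/(d^{n}\deg(C))$.
\end{lemma}
\begin{proof}
We argue by induction on the birth time. If the first claim holds for $X$, the exit $(z,j)$ of $X$ is taken with probability
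$m(X)e(z,j)/(d^{j+1}\deg(C))$. By Lemma~\ref{lem:conservation}, the probability of taking some exit with word $u$ is then
$\sum_{w(X')=u}\alpha(X')$. This proves the first claim, and the second one follows from it.
\end{proof}

The central estimate of the paper is the following bound for the length of the walk.

\begin{proposition}
\label{prop:entropy}
The expected number of components visited by the walk is at most
\begin{displaymath}
\frac{\log_{d}\delta+(k-1)n}{(1-\eta)^{2}\,k\,d^{k}}+\eta n+J.
\end{displaymath}
\end{proposition}
\begin{proof}
The walk visits at most $J$ components with $b(X)>n-J$. We divide the other components according to whether $\Gamma_{X}$ is balanced.
For each of them and for $y\in T_{\le J}$, Lemma~\ref{lem:curves}~\ref{it:c3} shows that the walk passes from $X$ to the word
\begin{displaymath}
u_{y}=\big(w(X),y,\varphi(y),\ldots,\varphi^{\ell(y)-1}(y)\big)
\end{displaymath}
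with conditional probability $\pi_{y}(\Gamma_{X})$. It also shows that these are the only steps that increase the birth time by at
most $J$.

We first treat the components for which $\Gamma_{X}$ is not balanced. Define the lifetime of a visited component $X$ as the birth
time of its successor minus $b(X)$, or as $n-b(X)$ if the walk stops at $X$. The lifetimes along a walk add up to $n$. If
$b(X)\le n-J$ and $L\le J$, the lifetime of $X$ is at least $L$ with conditional probability at least $\pi_{>L}(\Gamma_{X})$. By
Proposition~\ref{prop:balanced}, its conditional expectation is at least $1/\eta$ when $\Gamma_{X}$ is not balanced. So the expected
number of such components on the walk is at most $\eta n$.

We next treat the balanced ones. For $w\in\caW$, let $N(w)\ge 1$ be the number of words in $\caW$ that begin with $w$. The function
$\log N(w(X))$ does not increase along the walk, and its total decrease is at most $\log\#\caW$. Let $\Delta(X)\ge 0$ be the
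conditional expectation of its decrease in the step that leaves $X$, counted as zero if the walk stops. By Lemma~\ref{lem:walk},
\begin{equation}
\label{eq:total}
\sum_{X}\alpha(X)\Delta(X)\le\log\#\caW.
\end{equation}
Suppose that $b(X)\le n-J$ and that $\Gamma_{X}$ is balanced. For $y\in T_{\le L_{0}}$, the word $u_{y}$ is reached with positive
probability, so it lies in $\caW$. Put $\xi_{y}=N(u_{y})/N(w(X))$. The words $u_{y}$ differ in the letter that follows $w(X)$, and
therefore $\sum_{y}\xi_{y}\le 1$. Using $\log(\mu_{y}/\xi_{y})\ge 1-\xi_{y}/\mu_{y}$ and~\eqref{eq:L0}, and summing over
$y\in T_{\le L_{0}}$, we obtain
\begin{align*}
\Delta(X)\ge(1-\eta)\sum_{y}\mu_{y}\log\frac{1}{\xi_{y}}
&\ge(1-\eta)\Big(\sum_{y}\mu_{y}\log\frac{1}{\mu_{y}}+\sum_{y}\mu_{y}-1\Big) \\
&\ge(1-\eta)^{2}\,k\,d^{k}\log d.
\end{align*}
Together with~\eqref{eq:total} and Lemma~\ref{lem:count}, this bounds the expected number of these components by the first term in
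the statement.
\end{proof}

\subsection{The local estimate}

For $x\in\widetilde{C}(\Qb_{p})$, let $\iota(x)$ be the number of indices $0\le j<n$ such that $f^{j}(x)$ reduces to $I$.

\begin{theorem}
\label{thm:local}
There is a finite set $\Omega\subset\P^{k}(\kappa)$ with the following property. Let $\Pi$ be a hyperplane over $\Qb_{p}$ whose
reduction avoids $\Omega$. Then $(f^{n})^{\ast}\Pi$ is a divisor on $\widetilde{C}$, and the mean of $\iota$ over it is at most
\begin{equation}
\label{eq:U}
U\coloneqq\frac{\log_{d}\delta+(k-1)n}{(1-\eta)^{2}\,k\,d^{k}}+2\eta n+J.
\end{equation}
\end{theorem}
\begin{proof}
Let $\Omega$ consist of the images under $\phi_{n}$ of one point of each component, of the points where two components meet, and of
the points $z$ of all exits. It contains the images of the components that are not active.

The pull-back under $\phi_{n}$ of the closure of $\Pi$ contains no component of the special fiber. It is therefore finite and flat
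over the valuation ring of a finite extension over which $\Pi$ is defined. Each of its closed points lies on a single component,
which is active. By flatness, exactly $m(X)a_{n}(X)$ of the $d^{n}\deg(C)$ points of $(f^{n})^{\ast}\Pi$ specialize to $X$. None of
them specializes to the point of an exit, so for each of them $\iota$ is the number of letters $I$ in $w(X)$. By
Lemma~\ref{lem:walk}, the mean of $\iota$ is thus the expected number of letters $I$ in the word at which the walk stops.

A step through the exit $(z,j)$ of a component born at time $b$ appends the letters $\phi_{b}(z),\ldots,\phi_{j}(z)$. By
Lemma~\ref{lem:curves}~\ref{it:c2}, at most $1+(j-b)/J$ of them are equal to $I$. Hence the number of letters $I$ in the final word
is at most the number of steps plus $n/J$. Since $1/J\le\eta$, the theorem follows from Proposition~\ref{prop:entropy}.
\end{proof}

\section{The lower bound for the essential minimum}
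\label{sec:global}

In this section we show that small points have to return to the points of indeterminacy frequently, and we compare this with
Theorem~\ref{thm:local}.

\subsection{The Weil height of small points}

By Lemma~\ref{lem:heights}~\ref{it:h4}, a lower bound for the Weil height along an orbit gives a lower bound for the local terms.
The next proposition provides one with the constant that we need.

\begin{proposition}
\label{prop:aux}
Let $0<\eta<1$. There are an integer $D$ and real numbers $A_{1}\ge 1$ and $0<\eta_{1}\le\eta$ with the following property. Let
$f\in\End_{d}$ satisfy $h(f)\ge A_{1}$. Let $\caP$ be a set of primes modulo which $F$ is simply degenerate, and assume that
$\rho(\caP)\le\eta_{1}h(f)$. Then there is a hypersurface $S$ of degree $D$ such that
\begin{displaymath}
(d-1)h(x)\ge(k-\eta)h(f)-A_{1}\hh(x)\qquad\text{for all }x\in\P^{k}(\Qb)\setminus S.
\end{displaymath}
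\end{proposition}
\begin{proof}
Let $\tau>0$ be rational, and let $m,a$ be positive integers such that $D=(1+\tau)a\,d^{m}$ is an integer. They will be chosen at the
end. In this proof, $O(1)$ denotes a quantity bounded in terms of $k,d,\tau,m,a$. Let $G=(G_{0},\ldots,G_{k})$ be the $m$-th iterate
of $F$, and put $\sigma_{m}=(d^{m}-1)/(d-1)$. The coefficients of $G$ are polynomials of degree $\sigma_{m}$ in those of $F$, so
\begin{displaymath}
\log\vert\Res(G)\vert\le(k+1)d^{mk}\sigma_{m}h(f)+O(1).
\end{displaymath}

Let $p\in\caP$, and let $\caI_{p}$ be the ideal sheaf on $\P^{k}_{\Z_{p}}$ generated by $G_{0},\ldots,G_{k}$. Its zero set is the
finite set $T_{\le m}$ in the special fiber. Hence the Koszul complex of $G$ is a resolution of $\caO/\caI_{p}$. The determinant of
this complex in large degrees is the resultant (see~\cite[Chapter~13, \S~1, and Appendix~A]{GKZ}). It follows that the group of
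global sections of $\caO/\caI_{p}$ has order $\vert\Res(G)\vert_{p}^{-1}$.

The sheaf $\caI_{p}^{i}/\caI_{p}^{i+1}$ is generated by $\binom{i+k}{k}$ elements over $\caO/\caI_{p}$, and
$\sum_{i<a}\binom{i+k}{k}=\binom{a+k}{k+1}$. Therefore, the integral forms of degree $D$ that are sections of $\caI_{p}^{a}(D)$ for
all $p\in\caP$ form a sublattice of index at most $\vert\Res(G)\vert^{\binom{a+k}{k+1}}$ in a lattice of rank $\binom{D+k}{k}$. By
Minkowski's theorem, this sublattice contains a form $s\ne 0$ whose largest coefficient $\vert s\vert$ satisfies
\begin{displaymath}
\log\vert s\vert\le\theta\,a\,\sigma_{m}h(f)+O(1),\qquad\text{where}\quad
\theta=\frac{(k+1)d^{mk}\binom{a+k}{k+1}}{a\binom{D+k}{k}}.
\end{displaymath}
For fixed $\tau$ and $m$, we have $\theta\to(1+\tau)^{-k}$ as $a\to\infty$. We let $S$ be the zero set of $s$.

For $p\in\caP$ and $x\in\P^{k}(\Qb_{p})$, the choice of $s$ gives
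\begin{displaymath}
\log\frac{\vert s(x)\vert_{p}}{\Vert x\Vert_{p}^{D}}\le a\log\frac{\Vert G(x)\Vert_{p}}{\Vert x\Vert_{p}^{d^{m}}}
=-a\sum_{j=0}^{m-1}d^{m-1-j}\lambda_{p}(f^{j}(x)).
\end{displaymath}
The left-hand side is at most $0$ at the other primes, and at most $\log\vert s\vert+O(1)$ at the archimedean place. For an algebraic
point $x\notin S$, the product formula and Lemma~\ref{lem:heights}~\ref{it:h4} now yield
\begin{align*}
D\,h(x)+\log\vert s\vert+O(1)&\ge a\sum_{j=0}^{m-1}d^{m-1-j}\sum_{p\in\caP}\Lambda_{p}(f^{j}(x)) \\
&\ge a\big(d^{m}h(x)-h(f^{m}(x))+\sigma_{m}(1-\eta_{1})h(f)\big).
\end{align*}
By Lemma~\ref{lem:heights}~\ref{it:h3}, we have $h(f^{m}(x))\le d^{m}\hh(x)+c_{2}h(f)$. After multiplying by
$(d-1)/(\tau a\,d^{m})$, we arrive at
\begin{displaymath}
(d-1)h(x)\ge\bigg(\frac{(1-d^{-m})(1-\theta-\eta_{1})}{\tau}-\frac{(d-1)c_{2}}{\tau d^{m}}\bigg)h(f)-\frac{d-1}{\tau}\,\hh(x)-O(1).
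\end{displaymath}
Choose $\tau$ so that $(1-(1+\tau)^{-k})/\tau>k-\eta/2$. Then choose $m$ large, $a$ large, and $\eta_{1}$ small, in this order, so that
the coefficient of $h(f)$ is still greater than $k-\eta/2$. For large $h(f)$, the term $O(1)$ is at most $\eta\,h(f)/2$. This proves
the proposition.
\end{proof}

\subsection{The main theorem}

We can now establish the finiteness of the set~\eqref{eq:intro}.

\begin{theorem}
\label{thm:main}
Let $k,d\ge 2$ and $\varepsilon>0$. There are a constant $c>0$ and a subset $\sF\subseteq\End_{d}$ of density one such that, for
every $f\in\sF$ and every hypersurface $Y\subset\P^{k}_{\Qb}$ of degree $\delta$, only finitely many points $x\in Y(\Qb)$ satisfy
\begin{displaymath}
\hh(x)\le\frac{c\,h(f)}{\delta^{1+\varepsilon}}.
\end{displaymath}
\end{theorem}
\begin{proof}
Let $0<\eta<1$, to be chosen at the end in terms of $k$, $d$, and $\varepsilon$. Let $J$ and $\caV$ be as in
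Section~\ref{sec:local}, let $D$, $A_{1}$, and $\eta_{1}$ be as in Proposition~\ref{prop:aux}, and let $M$ and $\caU$ be attached to
$D$ and $\eta$ by Corollary~\ref{cor:zero}. We define $\sF$ by the conditions
\begin{displaymath}
F\in\caU(\Q),\qquad h(f)\ge\max(A_{1},c_{1}/\eta),\qquad\rho(\caP_{\caV}(f))\le\eta_{1}h(f).
\end{displaymath}
The first two conditions remove a set of density zero, so $\sF$ has density one by Lemma~\ref{lem:sieve}. Fix $f\in\sF$, put
$\caP=\caP_{\caV}(f)$, and let $S$ be the hypersurface given by Proposition~\ref{prop:aux}.

Let $n\ge 1$, and suppose that $Y$ contains infinitely many algebraic points with $\hh\le h(f)/d^{n}$. We will bound $n$ in terms of
$\delta$.

We start by choosing a curve. Let $V\subseteq Y$ be a component of positive dimension of the Zariski closure of these points. By
Lemma~\ref{lem:heights}~\ref{it:h3}, the points with $h\le(1+c_{2})h(f)$ are Zariski dense in $W=f^{n}(V)$. Let $W_{1}\subseteq W$
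be the curve provided by Lemma~\ref{lem:section}, and choose a curve $C\subseteq V$ with $f^{n}(C)=W_{1}$. We call an index
$0\le j<n$ \emph{admissible}, if $f^{j}(C)\not\subseteq S$. By Corollary~\ref{cor:zero}, at least $(1-\eta)n-M$ indices are
admissible.

Next, we choose points on the curve. Fix a number field over which $C$ and $Y$ are defined. For each $p\in\caP$ and each embedding of
this field into $\Qb_{p}$, Theorem~\ref{thm:local} gives a finite subset of $\P^{k}(\overline{\F}_{p})$. Let $\zeta$ be a root of
unity whose order is a sufficiently large prime. The reductions of its conjugates at the primes of $\caP$ have the same order, and a
point lies on $\Pi_{\xi}$ for at most $k$ values of $\xi$. Hence the reductions of all conjugates of $\Pi_{\zeta}$ avoid these finite
sets. In the same way, we can arrange that $W_{1}\not\subseteq\Pi_{\zeta}$, and that the points $x$ of the divisor
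\begin{displaymath}
\Sigma=(f^{n})^{\ast}\Pi_{\zeta}
\end{displaymath}
on $\widetilde{C}$ satisfy $f^{j}(x)\notin S$ for all admissible $j$.

We write $\langle\cdot\rangle$ for the mean over $\Sigma$, and we put $h_{j}=\langle h\circ f^{j}\rangle$. The push-forward of
$\Sigma$ under $f^{n}$ is a multiple of $W_{1}\cdot\Pi_{\zeta}$. Thus Lemma~\ref{lem:section} and
Lemma~\ref{lem:heights}~\ref{it:h3} give
\begin{equation}
\label{eq:small}
h_{n}\le c_{4}h(f)\qquad\text{and}\qquad\langle\hh\circ f^{j}\rangle\le c_{4}\,d^{j-n}h(f)\quad(0\le j\le n).
\end{equation}

We now estimate the quantity
\begin{displaymath}
Q=\sum_{j=0}^{n-1}\sum_{p\in\caP}\langle\Lambda_{p}\circ f^{j}\rangle
\end{displaymath}
from both sides. By Lemma~\ref{lem:heights}~\ref{it:h4}, we have
\begin{displaymath}
Q\ge(d-1)\sum_{j=0}^{n-1}h_{j}+h_{0}-h_{n}+(1-\eta)\,n\,h(f).
\end{displaymath}
For admissible $j$, Proposition~\ref{prop:aux} and~\eqref{eq:small} give $(d-1)h_{j}\ge(k-\eta-A_{1}c_{4}d^{j-n})h(f)$. For the other
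indices we use $h_{j}\ge 0$. Since $(k-\eta)(1-\eta)+1-\eta\ge k+1-(k+2)\eta$, we obtain
\begin{equation}
\label{eq:lower}
Q\ge\big((k+1-(k+2)\eta)\,n-A_{2}\big)h(f),\qquad\text{where}\quad A_{2}=kM+(A_{1}+1)c_{4}.
\end{equation}

For the upper bound, let $p\in\caP$. By Lemma~\ref{lem:heights}~\ref{it:h1}, we have
$\sum_{j<n}\lambda_{p}(f^{j}(x))\le r_{p}\,\iota(x)$. We apply Theorem~\ref{thm:local} to each conjugate of $(C,Y,\Pi_{\zeta})$ over
$\Qb_{p}$ and average. This gives $\sum_{j<n}\langle\Lambda_{p}\circ f^{j}\rangle\le r_{p}U$, with $U$ as in~\eqref{eq:U}. Summing
over $p$ and using Lemma~\ref{lem:heights}~\ref{it:h2}, we find
\begin{equation}
\label{eq:upper}
Q\le\big((k+1)d^{k}+\eta\big)\,U\,h(f).
\end{equation}

Combining~\eqref{eq:lower} and~\eqref{eq:upper}, and dividing by $h(f)$, we get
\begin{displaymath}
(k+1-(k+2)\eta)\,n-A_{2}\le\big((k+1)d^{k}+\eta\big)\bigg(\frac{\log_{d}\delta+(k-1)n}{(1-\eta)^{2}\,k\,d^{k}}+2\eta n+J\bigg).
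\end{displaymath}
This inequality has the form $u_{1}(\eta)\,n\le u_{2}(\eta)\log_{d}\delta+A_{3}$, where both $u_{1}(\eta)$ and $u_{2}(\eta)$ tend to
$(k+1)/k$ as $\eta\to 0$. We choose $\eta$ so that $u_{1}(\eta)>0$ and $u_{2}(\eta)\le(1+\varepsilon)u_{1}(\eta)$. Then
\begin{displaymath}
n\le(1+\varepsilon)\log_{d}\delta+A_{4},
\end{displaymath}
with a constant $A_{4}>0$ that depends only on $k$, $d$, and $\varepsilon$.

Finally, let $n$ be the least integer that violates this bound. Then $Y$ contains only finitely many algebraic points with
$\hh\le h(f)/d^{n}$, and $d^{n}\le d^{A_{4}+1}\delta^{1+\varepsilon}$. The theorem follows with $c=d^{-A_{4}-1}$.
\end{proof}

\begin{corollary}
\label{cor:ess}
Let $f\in\sF$, and let $V\subset\P^{k}_{\Qb}$ be a subvariety with $0<\dim(V)<k$. Then its essential minimum with respect to $\hh$
satisfies
\begin{displaymath}
\ess_{f}(V)\ge\frac{c\,h(f)}{\omega(V)^{1+\varepsilon}}\ge\frac{c\,k^{-1-\varepsilon}\,h(f)}{\deg(V)^{(1+\varepsilon)/(k-\dim(V))}}.
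\end{displaymath}
\end{corollary}
\begin{proof}
The first inequality follows by applying Theorem~\ref{thm:main} to a hypersurface of degree $\omega(V)$ that contains $V$. The second
one follows from Chardin's bound $\omega(V)\le k\deg(V)^{1/(k-\dim(V))}$, see~\cite{Ch}.
\end{proof}

\begin{remark}
The theorem is sharp up to $\varepsilon$. The hyperplane $x_{0}=0$ contains infinitely many points whose other coordinates are roots
of unity. For $f\in\sF$, they satisfy $\hh\le c_{2}h(f)$ by Lemma~\ref{lem:heights}~\ref{it:h3}. The preimage of this hyperplane
under $f^{n}$ is a hypersurface of degree $\delta=d^{n}$ with infinitely many points of canonical height at most $c_{2}h(f)/\delta$.
\end{remark}

\begin{remark}
Some maps have to be excluded from Theorem~\ref{thm:main}, for instance those with an invariant hypersurface. Our set $\sF$ depends
on $\varepsilon$, since Proposition~\ref{prop:balanced} controls only finitely many levels of the backward orbit of $I$. We do not
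know whether the theorem holds with $\varepsilon=0$, or on a Zariski open set of maps. We have not computed the constant $c$; this
would require in particular an explicit value of the integer $M$ in Corollary~\ref{cor:zero}.
\end{remark}

\end{document}
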